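\documentclass[a4paper,reqno,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}

\title[Local limits of periodic dimer models]{Local limits of periodic dimer models are determined by the slope of the mean height}
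\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the dimer model on a non-degenerate periodic planar bipartite graph, we prove that a sequence of domains converges locally to the ergodic Gibbs measure of a given liquid or gaseous slope if and only if its mean height is asymptotically linear, with that slope, on some diverging scale. This determines how large a boundary perturbation the local limit can withstand. It also proves the local statistics conjecture of Cohn, Kenyon and Propp for domino tilings, and its extension to all these graphs.
\end{abstract}

\maketitle

\section{Introduction}

A random tiling of a large planar region feels its boundary everywhere, since the densities of the tiles at any point depend on the shape of the whole region. One expects, however, that nothing but these densities is transmitted to the scale of a single tile. We prove this for dimer models on periodic graphs, which include domino and lozenge tilings.

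Let $G$ be a $\Z^2$-periodic weighted planar bipartite graph, non-degenerate in the sense of Section~\ref{sec:dimers}. The slopes available to its height functions form a polygon $N$. Each $s$ in the interior $N^\circ$ is the slope of a unique ergodic Gibbs measure $\mu_s$, and these are the liquid and gaseous phases. For a finite domain $D$, we write $\mu_D$ for the dimer measure and $u_D$ for the expected height function. We say that $(r_n)$ is a \emph{flat scale of slope $s$} for domains $(D_n)$ if $r_n\to\infty$, $D_n$ contains the ball $B(0,r_n)$ for large $n$, and
\[
\osc_{x\in B(0,r_n)}\big(u_{D_n}(x)-s\cdot x\big)=o(r_n),
\]
where $\osc=\sup-\inf$.

\begin{theorem}\label{thm:main}
Let $s\in N^\circ$ and let $(D_n)$ be any sequence of domains. Then $\mu_{D_n}$ converges locally to $\mu_s$ if and only if $(D_n)$ has a flat scale of slope $s$.
\end{theorem}

Laslier \cite{Las} proved that, for uniform lozenge tilings, local convergence to $\mu_s$ survives bounded changes of the boundary height. Theorem~\ref{thm:main} gives the exact order of the changes that are allowed. Say that $D$ and $D'$ are \emph{$\Delta$-close around} a ball if both contain a Jordan domain $\Omega$ containing that ball, and $\osc_{\partial\Omega}(h_M-h_{M'})\le\Delta$ for all dimer configurations $M$ of $D$ and $M'$ of $D'$.

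\begin{theorem}\label{thm:stable}
Assume that $\mu_{D_n}$ converges locally to $\mu_s$ with $s\in N^\circ$, and let $\Delta_n\ge1$.
\begin{enumerate}
\item If $\Delta_n=o(r_n)$ for a flat scale $(r_n)$ of slope $s$, and $D_n'$ is $\Delta_n$-close to $D_n$ around $B(0,r_n)$, then $\mu_{D'_n}$ converges locally to $\mu_s$.
\item If there is no such flat scale, then the convergence can be destroyed by translating $D_n$ by a vector of length $O(\Delta_n)$.
\end{enumerate}
\end{theorem}

Under this assumption every sequence that diverges slowly enough is a flat scale, so bounded $\Delta_n$ is always allowed, as in \cite{Las}. In the setting of the next corollary, every $\Delta_n=o(n)$ is allowed.

\begin{corollary}\label{cor:CKP}
Assume that the domains $n^{-1}D_n$ contain a fixed neighbourhood of a point $x_0$, on which their rescaled mean heights converge uniformly to a limit shape $v$. Assume that $v$ is differentiable at $x_0$ and that $\nabla v(x_0)\in N^\circ$. If $x_n\in\Z^2$ and $x_n/n\to x_0$, then $\mu_{D_n}$ converges locally around $x_n$ to $\mu_{\nabla v(x_0)}$.
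\end{corollary}

For uniform domino tilings, this is the local statistics conjecture of Cohn, Kenyon and Propp \cite[Conjecture 13.5]{CKP}. We can also remove the assumption of translation invariance from Sheffield's uniqueness theorem \cite{She}.

\begin{corollary}\label{cor:Gibbs}
Let $s\in N^\circ$ and let $\nu$ be any Gibbs measure under which, almost surely, $\liminf_{R\to\infty}R^{-1}\osc_{B(0,R)}(h_M(x)-s\cdot x)=0$. Then $\nu=\mu_s$.
\end{corollary}

The closest earlier result is due to Aggarwal \cite{Agg}, who proved Corollary~\ref{cor:CKP} for uniform lozenge tilings of simply connected domains. He first shows that the height is nearly linear on mesoscopic scales, and then couples the tiling with non-intersecting Bernoulli walks, an exactly solvable model specific to the hexagonal lattice. For dominoes and for periodic weights, local limits were to our knowledge known only in special families of domains where the inverse Kasteleyn matrix can be analysed. Examples are Temperleyan domains \cite{Ken00} and Aztec diamonds \cite{CJY,BB}; see also \cite{BBG} for a recent family.

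Our starting point is that \emph{every} finite domain has a gauge $\vp$ in which both the Kasteleyn matrix and its inverse have entries bounded by $1$. We show that $\vp$ and the mean height are approximately conjugate for the Legendre duality between free energy and surface tension, with a polynomially small error. This lets us carry flatness from the scale $r_n$ down to scales of order one, and then bound the growth of the inverse Kasteleyn matrix. A Liouville-type argument identifies the limit.

Several of the ideas have antecedents. The descent through scales follows the plan of \cite{Agg}, and our way of carrying it out, by compactness and convex duality, comes from homogenisation theory \cite{AL,AKM}. The continuum analogue of $\vp$ appears in \cite{KO,ADPZ}. Boundedness of the inverse Kasteleyn matrix in a suitable gauge is used, as a hypothesis, in \cite{CLR}. Our construction of the gauge is a path-switching argument in the style of Kuo \cite{Kuo}.

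\medskip

Section~\ref{sec:previous} fixes the notation and states the known results that we use. In Section~\ref{sec:robustness} we derive all the statements above from a growth property of the inverse Kasteleyn matrix. That property is established in Section~\ref{sec:tempered}.

\section{Previous results}\label{sec:previous}

\subsection{Dimer model}\label{sec:dimers}

The graph $G$ is connected, simple and bipartite, and is drawn in the plane with polygonal edges and bounded faces. The drawing, the black and white colouring and the weights $\omega(e)>0$ are invariant under $\Z^2$, and $G/\Z^2$ is finite. For an edge $e=wb$ and a function $\vp$ on vertices, put $\vec e=b-w$ and $d\vp(e)=\vp(b)-\vp(w)$. A \emph{fractional matching} is a non-negative function on edges that sums to $1$ around each vertex. We assume that $G$ is \emph{non-degenerate}: some periodic fractional matching is positive on all edges. This holds for every regular graph, and so for the square, hexagonal and square-octagon lattices with any periodic weights. Constants $c,C>0$ may depend on $G$ and $\omega$ and may change from line to line.

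Fix a periodic real function $p_0$ on edges that sums to $1$ around each vertex, normalised by $\sum_{e\in G/\Z^2}p_0(e)\vec e=0$. The \emph{height} $h_p$ of a fractional matching $p$ is defined up to an additive constant. It is constant on faces, and it increases by $p(e)-p_0(e)$ when $e$ is crossed with its black end on the left. In other words, if $\perp$ denotes rotation by $\pi/2$, the vector measure $\nabla^\perp h_p$ is the flow $p-p_0$ directed from white to black. When $p$ is periodic, so is $h_p(x)-s\cdot x$, where the \emph{slope} $s$ is given by
\[
s^\perp=\sum_{e\in G/\Z^2}p(e)\vec e .
\]
These slopes form the convex polygon $N$. Taking convex combinations, we see that each $s\in N^\circ$ is the slope of a periodic fractional matching $p_s\ge c$, with $c$ uniform on compact subsets of $N^\circ$.

A \emph{domain} is a finite induced subgraph $D$ of $G$ having a perfect matching. The measure $\mu_D$ gives to a perfect matching $M$ the probability $\prod_{e\in M}\omega(e)/Z(D)$. We use the notation $Z$ for the partition function of any subgraph. Local convergence means convergence of the probabilities of cylinder events. We say that $D$ \emph{contains} $\Omega\subset\R^2$ if it contains all the vertices of all the faces meeting $\Omega$. For simply connected $\Omega$, the heights $h_M$ and their mean $u_D$ are then defined on $\Omega$. On a ball contained in $D$, all these functions satisfy
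\begin{equation}\label{eq:lip}
|h(x)-h(y)|\le C(1+|x-y|).
\end{equation}

\subsection{Kasteleyn theory and Gibbs measures}

Let $K(w,b)=\pm\omega(wb)$ be a periodic Kasteleyn matrix of $G$. A domain $D$, being planar, has a Kasteleyn matrix $K_D$. If $D$ contains $B(0,r)$, we may and do choose its signs so that $K_D=K$ on $B(0,r-C)$. Then $Z(D)=|\det K_D|$ and, for distinct edges \cite{Ken97},
\begin{equation}\label{eq:det}
\mu_D(w_1b_1,\dots,w_kb_k\in M)=\prod_iK_D(w_i,b_i)\,\det\big(K_D^{-1}(b_i,w_j)\big)_{i,j\le k}.
\end{equation}

Now let $(b_i)$, $(w_j)$ be the vertices of a fundamental domain. For $\lambda\in\R^2$ and $z\in(\mathbb C^*)^2$ set
\[
\widehat K^\lambda(z)_{ji}=\sum_{x\in\Z^2}K(w_j,b_i+x)\,e^{\lambda\cdot(b_i+x-w_j)}z^x,\qquad P(z)=\det\widehat K^0(z).
\]
With $d\theta$ the uniform probability measure on the unit torus $\T^2$, the free energy and the surface tension are the convex functions
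\[
F(\lambda)=\int_{\T^2}\log|\det\widehat K^\lambda(\theta)|\,d\theta,\qquad \sigma(s)=\sup_{\lambda}\big(\lambda\cdot s^\perp-F(\lambda)\big).
\]
Up to a linear term, $F$ is the Ronkin function of $P$. For $s\in N^\circ$, the supremum is attained on a non-empty compact convex set $\cH(s)$.

\begin{theorem}[\cite{She}, {\cite[Sections 2--5]{KOS}}]\label{thm:KOS}
Let $s\in N^\circ$.
\begin{enumerate}
\item There is a unique translation invariant ergodic Gibbs measure $\mu_s$ of slope $s$. Its correlations decay, so it is mixing.
\item The function $\sigma$ is strictly convex on $N^\circ$. If $s$ is outside a finite set $\cG$, then $\cH(s)$ is a single point, near which $F$ is smooth with positive definite Hessian. Hence $\sigma$ is smooth with positive definite Hessian on $N^\circ\setminus\cG$.
\item For each $\lambda$, the polynomial $P$ has at most two zeros with $\log|z|=\lambda$. If $\cH(s)$ is not a single point, then all zeros with $\log|z|\in\cH(s)$ are real.
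\end{enumerate}
\end{theorem}

Here operations on $z$ are taken coordinatewise. Part (3) holds because $\{P=0\}$ is a Harnack curve, and a set $\cH(s)$ that is not a point is the closure of a hole of its amoeba. The gaseous slopes belong to $\cG$.

\subsection{Double dimer model}

The union of two independent dimer configurations consists of double edges, loops and, if the domains differ, paths. The loops and paths are the level lines of the difference of the heights. Given the union, the loops contribute independent uniform signs to this difference. For two samples of $\mu_D$, at most $C(1+|x-y|)$ loops separate $x$ from $y$, so on a ball contained in $D$,
\begin{equation}\label{eq:var}
\Var\big(h_M(x)-h_M(y)\big)\le C(1+|x-y|).
\end{equation}

\begin{lemma}\label{lem:compare}
If $D$ and $D'$ are $\Delta$-close around a ball, then $u_D-u_{D'}$ has oscillation at most $\Delta$ on that ball.
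\end{lemma}

\begin{proof}
As in \cite{Las}, take independent samples $M,M'$, and normalise the heights at a point of $\partial\Omega$. Remove from $h_M-h_{M'}$ the contribution of the loops lying in the interior of $\Omega$. This changes neither its mean nor its values on $\partial\Omega$. The remaining level lines are disjoint and reach $\partial\Omega$, so every value of the new function is attained on $\partial \Omega$. Its oscillation is therefore at most $\Delta$, and we take expectations.
\end{proof}

\subsection{Limit shapes}

A \emph{minimiser} is a Lipschitz function $v$ on the unit disc, with $\nabla v\in N$ almost everywhere, that minimises $\int\sigma(\nabla v)$ among such functions with the same boundary values.

\begin{theorem}[\cite{CKP}; see \cite{She,KOS,Kuc} for periodic graphs]\label{thm:VP}
Suppose that $D_n$ contains $B(x_n,r_n)$ and $r_n\to\infty$. Then every uniform subsequential limit on the unit disc of $y\mapsto r_n^{-1}(u_{D_n}(x_n+r_ny)-u_{D_n}(x_n))$ is a minimiser.
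\end{theorem}

The variational principle is usually stated with deterministic boundary heights. The form above follows by conditioning outside the ball, since by \eqref{eq:lip} and \eqref{eq:var} the height is uniformly within $o(r_n)$ of its mean with high probability.

\begin{theorem}[{\cite[Theorem 1.3]{DS}}]\label{thm:DS}
If the gradient of a minimiser $v$ is discontinuous at an interior point $x$, then there are a side $[q,q']$ of $N$ and a segment perpendicular to that side, joining $x$ to the unit circle, along which $v(y)=v(x)+q\cdot(y-x)$.
\end{theorem}

In the proof of Theorem~\ref{thm:main}, these two results are needed only when $s\in\cG$.

\section{Robustness}\label{sec:robustness}

An inverse Kasteleyn matrix satisfies one linear equation in each of its two variables. Under a growth bound, these equations force it to be almost periodic when both variables are translated together. Mixing of $\mu_s$ then rules out every non-trivial frequency.

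\subsection{The tempered property}

\begin{definition}
A sequence of domains $(D_n)$ exhausting the plane is \emph{tempered with slope} $s\in N^\circ$ if every subsequence has a further subsequence along which $u_{D_n}-u_{D_n}(0)\to u$ and $K_{D_n}^{-1}\to A$ pointwise, with the following bounds. For every $\ve>0$ there is $C_\ve$ such that, for all points $x,y$ and all vertices $b,w$,
\begin{align}
|u(x)-u(y)-s\cdot(x-y)|&\le\ve|x-y|+C_\ve,\label{eq:T1}\\
|A(b,w)|&\le C_\ve\exp\Big(\max_{\lambda\in\cH(s)}\lambda\cdot(b-w)+\ve|b-w|\Big).\label{eq:T2}
\end{align}
\end{definition}

\begin{proposition}\label{prop:tempered}
A sequence of domains with a flat scale of slope $s\in N^\circ$ is tempered with slope $s$.
\end{proposition}

We admit this proposition until Section~\ref{sec:tempered}.

\subsection{Proof of robustness}

\begin{lemma}\label{lem:liouville}
Let $A$ satisfy $KA=I$, $AK=I$ and \eqref{eq:T2}. For all $b$ and $w$, the function $x\mapsto A(b+x,w+x)$ on $\Z^2$ is a trigonometric polynomial, that is, a finite linear combination of characters $\theta^x$ with $\theta\in\T^2$.
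\end{lemma}

\begin{proof}
For $x,y\in\Z^2$ put $f(x,y)=A(b+x+y,w+x)$. Let a monomial $\theta^kz^l$ act on such functions by the shift $(x,y)\mapsto(x+k,y+l)$. The equations $KA=I$ and $AK=I$ are convolution equations in the black and in the white variable respectively. Multiplying them by the adjugate of $\widehat K^0$, we find that
\begin{equation}\label{eq:twoeq}
P(z)f\quad\text{and}\quad P(z/\theta)f\quad\text{do not depend on }x.
\end{equation}
Let $\Theta$ consist of $(1,1)$ and of all $\theta\in\T^2$ such that $P(z)=P(z/\theta)=0$ for some $z$ with $\log|z|\in\cH(s)$. This set is finite by Theorem~\ref{thm:KOS}(3).

Fix $\theta_0\notin\Theta$. By compactness, for $\ve$ small, $P(z)$ and $P(z/\theta_0)$ have no common zero with $\log|z|$ in the closed $\ve$-neighbourhood $\cH_\ve$ of $\cH(s)$. The weight $\rho(l)=\exp(\max_{\lambda\in\cH_\ve}\lambda\cdot l)$ is submultiplicative, so the Laurent series $\sum c_lz^l$ with $\sum|c_l|\rho(l)<\infty$ form a commutative Banach algebra $\mathcal W$. As $\cH_\ve$ is convex, the characters of $\mathcal W$ are the evaluations at the points $z$ with $\log|z|\in\cH_\ve$. Our two polynomials thus lie in no common maximal ideal, and there are $\alpha,\beta\in\mathcal W$ such that
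\[
R(\theta):=\alpha P(z)+\beta P(z/\theta)\quad\text{satisfies}\quad R(\theta_0)=1 .
\]
The map $R:\T^2\to\mathcal W$ is smooth, so it has a smooth inverse on a neighbourhood $U$ of $\theta_0$, which we choose not to contain $(1,1)$.

Let $\chi\in C_c^\infty(U)$. The Fourier coefficients of $\chi R^{-1}$ are summable in $\mathcal W$, so $\chi R^{-1}$ acts on the functions bounded by a multiple of $\rho(y)$. By \eqref{eq:T2}, $f$ is such a function, and $\chi f=(\chi R^{-1})(Rf)$. By \eqref{eq:twoeq}, $Rf$ does not depend on $x$. On such a function $\chi R^{-1}$ acts through its value at $\theta=(1,1)$, which is $0$. Hence $\chi f=0$.

It follows that the Fourier transform of the bounded function $f(\cdot,0)$ is a distribution supported on the finite set $\Theta$. So $f(x,0)=\sum_{\theta\in\Theta}q_\theta(x)\theta^x$ for some polynomials $q_\theta$, and boundedness forces these to be constant.
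\end{proof}

\begin{theorem}\label{thm:rob}
If $(D_n)$ is tempered with slope $s$, then $\mu_{D_n}$ converges locally to $\mu_s$.
\end{theorem}

\begin{proof}
Take a subsequence as in the definition. By \eqref{eq:det}, $\mu_{D_n}$ converges along it to a Gibbs measure $\nu$ whose cylinder probabilities are polynomials in the entries of $A$. We must show that $\nu=\mu_s$.

Since $K$ has finite range, $KA=I$ and $AK=I$. By Lemma~\ref{lem:liouville}, $x\mapsto\nu(E+x)$ is a trigonometric polynomial for each cylinder event $E$. Therefore the limits
\[
\nu_\theta(E)=\lim_{k\to\infty}(2k+1)^{-2}\sum_{|x|_\infty\le k}\theta^{-x}\nu(E+x)
\]
exist, only finitely many are non-zero for a given $E$, and their sum is $\nu(E)$.

The average $\bar\nu=\nu_{(1,1)}$ is a translation invariant Gibbs measure. The bounds \eqref{eq:var} and \eqref{eq:T1} are uniform in the position, so
\[
\E_{\bar\nu}|h(x)-h(0)-s\cdot x|^2=o(|x|^2).
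\]
Thus almost every ergodic component of $\bar\nu$ has slope $s$, and $\bar\nu=\mu_s$ by Theorem~\ref{thm:KOS}(1).

For $\theta\ne(1,1)$ we have $|\nu_\theta(E)|\le\mu_s(E)$ and $\nu_\theta(E+x)=\theta^x\nu_\theta(E)$. So $\nu_\theta$ extends to a complex measure with a bounded density with respect to $\mu_s$, and translations multiply this density by a non-trivial character. Since $\mu_s$ is mixing, the density vanishes. Hence $\nu=\mu_s$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A flat scale gives convergence by Proposition~\ref{prop:tempered} and Theorem~\ref{thm:rob}. Conversely, suppose that $\mu_{D_n}\to\mu_s$. Then the domains exhaust the plane, and $u_{D_n}-u_{D_n}(0)$ converges pointwise to the mean height of $\mu_s$, which is $s\cdot x+O(1)$. So any sequence that diverges slowly enough is a flat scale.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
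In case (1), Lemma~\ref{lem:compare} shows that $(r_n)$ is also a flat scale for $(D'_n)$, and Theorem~\ref{thm:main} applies.

For (2), suppose that $\mu_{D_n-x_n}\to\mu_s$ for all $x_n\in\Z^2$ with $x_n=O(\Delta_n)$. For each fixed $t\ge1$, the convergence is then uniform over $|x_n|\le 2t\Delta_n$. Hence $D_n$ eventually contains $B(0,t\Delta_n)$, and its edge probabilities in this ball are uniformly within $o(1)$ of those of $\mu_s$. The oscillation of $u_{D_n}(x)-s\cdot x$ on the ball is thus at most $o(t\Delta_n)+C$, with $C$ independent of $t$. If $t_n\to\infty$ slowly enough, then $t_n\Delta_n$ is a flat scale, contrary to the assumption.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:CKP}]
Let $s=\nabla v(x_0)$. By differentiability,
\[
\lim_{t\to0}\ \limsup_{n\to\infty}\ (tn)^{-1}\osc_{B(x_n,tn)}\big(u_{D_n}(x)-s\cdot x\big)=0 .
\]
So $t_nn$ is a flat scale for $(D_n-x_n)$ whenever $t_n\to0$ slowly enough.
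\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:Gibbs}]
Sample $M$ from $\nu$. For an integer $R$, let $D_R$ be the domain covered by the dimers of $M$ that lie in $B(0,R)$. Let $E$ be a cylinder event. By the Gibbs property and backward martingale convergence, $\mu_{D_R}(E)$ converges almost surely to a variable with mean $\nu(E)$.

Almost surely, there is a subsequence along which the rescaled boundary heights of $D_R$ converge to $s\cdot x$. By Jensen's inequality, the only minimiser with these boundary values is $s\cdot x$. Theorems~\ref{thm:VP} and~\ref{thm:main} give $\mu_{D_R}(E)\to\mu_s(E)$ along this subsequence, so $\nu(E)=\mu_s(E)$.
\end{proof}

\begin{remark}
Two natural strengthenings are false, already for lozenges. First, one cannot allow $s\in\partial N$. Such a slope is the asymptotic slope of many non-periodic tilings that use only two types of lozenges, and a finite union of tiles of such a tiling has no other tiling. Second, one cannot replace $r_n$ in Theorem~\ref{thm:stable} by the distance from $0$ to the boundary. Indeed, attach six arbitrarily large rhombi around a regular hexagon, in a pinwheel. The tiling of each rhombus is forced from its outer acute corner, so this increases the distance to the boundary without changing the measure in the hexagon.
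\end{remark}

\section{Proof of the tempered property}\label{sec:tempered}

In this section $D$ is an arbitrary domain, $u=u_D$ and $p(e)=\mu_D(e\in M)$. No constant depends on $D$. We say that $u$ is \emph{$\ve$-flat with slope $s$ on $B(x,r)$} if $D$ contains this ball and $\osc_{y\in B(x,r)}(u(y)-s\cdot y)\le\ve r$.

\subsection{A gauge for an arbitrary domain}

Given a function $\vp$ on the vertices of $D$, we write $Z^\vp$ for partition functions computed with the weights $\omega^\vp(e)=\omega(e)e^{d\vp(e)}$. These weights define the same measure $\mu_D$.

\begin{lemma}\label{lem:gauge}
There is a real function $\vp$ on the vertices of $D$ such that
\begin{enumerate}
\item $p(e)\le\omega^\vp(e)\le1$ for every edge $e$ of $D$;
\item $|K_D^{-1}(b,w)|\le e^{\vp(b)-\vp(w)}$ for all $b,w$;
\item $Z^\vp(D\setminus S)\le k!\,Z^\vp(D)$ for every set $S$ of $k$ black and $k$ white vertices.
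\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Xi(b,w)=Z(D\setminus\{b,w\})/Z(D)$, so that $p(wb)=\omega(wb)\Xi(b,w)$ for an edge $wb$. We claim that, for all $b,w$ and every edge $e=w'b'$,
\begin{equation}\label{eq:super}
\Xi(b,w')\,\omega(e)\,\Xi(b',w)\le\Xi(b,w).
\end{equation}
If $b=b'$ or $w=w'$, this follows from $p(e)\le1$. Otherwise, let $M_1$ and $M_2$ be perfect matchings of $D\setminus\{b,w'\}$ and $D\setminus\{b',w\}$. The path of $M_1\cup M_2$ that starts at $w'$ ends, by parity, at $b$ or at $w$. Exchange $M_1$ and $M_2$ along this path, and then add $e$ to the second matching. We obtain a perfect matching of $D$ and one of $D\setminus\{b,w\}$, with the same total weight as $(M_1,e,M_2)$. The edge $e$ belongs only to the latter if the path ends at $b$, and only to the former if it ends at $w$. So the operation can be undone, and it is injective. This proves \eqref{eq:super}.

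Consider the directed graph with an arc $b\to w$ of length $\log\omega(wb)$ for each edge of $D$, and an arc $w\to b$ of length $\log\Xi(b,w)$ whenever $\Xi(b,w)>0$. By repeated use of \eqref{eq:super}, the length of any directed cycle is at most $\log p(e)\le0$ for one of its edges $e$. Let $\vp(v)$ be the largest length of a directed path, possibly empty, ending at $v$. Then
\[
\omega(wb)\le e^{\vp(w)-\vp(b)},\qquad\Xi(b,w)\le e^{\vp(b)-\vp(w)} .
\]
This gives (1), and (3) for $k=1$. It also gives (2), since $|K_D^{-1}|\le\Xi$ by Cramer's rule.

For general $k$, fix a black vertex $b\in S$. In the union of a perfect matching of $D$ and one of $D\setminus S$, the path starting at $b$ ends at a white vertex $w\in S$. Exchanging the matchings along it shows that
\[
Z^\vp(D)\,Z^\vp(D\setminus S)\le\sum_{w\in S\text{ white}}Z^\vp(D\setminus\{b,w\})\,Z^\vp\big(D\setminus(S\setminus\{b,w\})\big),
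\]
and (3) follows by induction.
\end{proof}

We fix such a $\vp$ from now on. Flatness of $u$ gives a first bound on its gradient.

\begin{lemma}\label{lem:L1}
Let $\cC\subset N^\circ$ be compact. There are $\ve_0,r_0,C>0$ such that, if $r\ge r_0$ and $u$ is $\ve_0$-flat on $B(x,r)$ with a slope $s\in\cC$, then
\[
\sum_{e\subset B(x,3r/5)}|d\vp(e)|\le Cr^2 .
\]
\end{lemma}

\begin{proof}
Let $h_s$ be the height of $p_s$, normalised so that $|u-h_s|\le2\ve_0r$ on $B(x,r)$. Choose a function $\psi\ge0$ on faces that vanishes on $B(x,2r/3)$, exceeds $2\ve_0r$ outside $B(x,5r/6)$, and changes by at most $C\ve_0$ across each edge. As $p_s\ge c$, the functions $h_s\pm\psi$ are heights of fractional matchings when $\ve_0$ is small. This property is a family of one-sided bounds on differences, so it is preserved by maxima and minima. Hence
\[
\max\big(h_s-\psi,\min(u,h_s+\psi)\big)
\]
is the height on $B(x,r)$ of a fractional matching $p'$. It equals $p_s$ on $B(x,3r/5)$, and it equals $p$ near the boundary of $B(x,r)$.

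The flow $p'-p$ is divergence free with compact support, so $\sum(p'-p)\,d\vp=0$. Put $t(e)=-\log\omega^\vp(e)$. By Lemma~\ref{lem:gauge}(1), $t\ge0$ and $pt\le te^{-t}\le1$. Summing over the edges of $B(x,r)$,
\[
\sum p't=\sum pt-\sum(p'-p)\log\omega\le Cr^2 .
\]
The result follows because $p'\ge c$ on $B(x,3r/5)$ and $|d\vp|\le t+C$.
\end{proof}

\subsection{Duality between the gauge and the height}

We extend $\vp$ to a continuous function that is affine on each triangle of a fixed periodic triangulation refining $G$. Each added vertex takes the value at some vertex of a face containing it. Thus $|\nabla\vp|$ is bounded by a constant times the sum of $|d\vp|$ over nearby edges. The signed measure
\[
m=\nabla\vp\cdot\nabla^\perp u
\]
is carried by the edges of $G$ and involves only tangential derivatives of $\vp$. Its mass on $e$ is $(p-p_0)(e)\,d\vp(e)$. For smooth compactly supported $\chi$, integration by parts gives
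\begin{equation}\label{eq:parts}
\int\chi\,dm=-\int u\,\nabla\vp\cdot\nabla^\perp\chi .
\end{equation}

Let $\ell$ be a large integer and $\Lambda_y=y+[-\ell/2,\ell/2)^2$. For a function or a measure $f$, put $f_\ell(y)=\ell^{-2}\int_{\Lambda_y}f$. Let $T(y)$ be the sum of $|d\vp(e)|$ over the edges within a large fixed distance of $\partial\Lambda_y$.

\begin{lemma}\label{lem:box}
For almost every $y$ such that $D$ contains $B(y,2\ell)$, and every $\lambda\in\R^2$, we have at $y$
\[
F(\nabla\vp_\ell)-F(\lambda)+\lambda\cdot\nabla^\perp u_\ell\le m_\ell+C(1+|\lambda|)\frac{\log\ell}{\ell}+C\frac{T}{\ell^2}.
\]
\end{lemma}

\begin{proof}
Identify $\Lambda=\Lambda_y$ with the set of vertices in it. Sums over edges in this proof run over the edges whose white end is in $\Lambda$. These are in bijection with the edges of the torus $G/\ell\Z^2$. From the definitions and the normalisation of $p_0$,
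\begin{equation}\label{eq:sums}
\sum(p-p_0)\,d\vp=\ell^2m_\ell+O(T),\qquad\sum p(e)\vec e=\ell^2\nabla^\perp u_\ell+O(\ell).
\end{equation}
If $p'$ is a periodic fractional matching of slope $s'$, then $h_{p'}(x)-s'\cdot x$ is bounded uniformly in $p'$. Stokes' formula on $\Lambda$ therefore gives
\begin{equation}\label{eq:sums2}
\sum(p'-p_0)\,d\vp=\ell^2\nabla\vp_\ell\cdot s'^\perp+O(T)=\sum p'(e)\,\nabla\vp_\ell\cdot\vec e+O(T).
\end{equation}
Let $W$ be the maximum of $\log Z^\vp(\Lambda\setminus S')$ over all sets $S'$ of vertices of $\Lambda$ having a neighbour outside $\Lambda$. We bound $W$ from both sides.

For $\lambda\in\R^2$ and $\theta\in\T^2$, let $K^\lambda_\theta$ be the Kasteleyn matrix of $G/\ell\Z^2$ with weights $\omega(e)e^{\lambda\cdot\vec e}$, in which the translates of an edge from $w_j$ to $b_i+x$ carry the extra factor $\theta^x$. By the discrete Fourier transform, it is unitarily equivalent to the direct sum of the $\ell^2$ blocks $\widehat K^\lambda(\theta\zeta)$, where $\zeta_1^\ell=\zeta_2^\ell=1$. In particular $\int\log|\det K_\theta^\lambda|\,d\theta=\ell^2F(\lambda)$.

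\emph{Step 1: lower bound.} Let $\lambda'=\nabla\vp_\ell(y)$ and consider the dimer model on the torus with weights $\omega(e)e^{\lambda'\cdot\vec e}$. Its partition function is at least $|\det K_\theta^{\lambda'}|$ for all $\theta$, hence at least $e^{\ell^2F(\lambda')}$. Its edge probabilities form a $\Z^2$-periodic fractional matching $p'$. By Jensen's inequality, the logarithm of the partition function of the torus with the weights $\omega^\vp$ is at least
\[
\ell^2F(\lambda')+\sum p'(e)\big(d\vp(e)-\lambda'\cdot\vec e\,\big).
\]
This logarithm is also at most $W+C\ell$, since at most $C\ell$ edges leave $\Lambda$ and their weights are at most $1$. By \eqref{eq:sums2},
\begin{equation}\label{eq:step1}
W\ge\ell^2F(\nabla\vp_\ell)+\sum p_0\,d\vp-C(\ell+T).
\end{equation}

\emph{Step 2: typical boundary conditions are nearly optimal.} Sample $M$ from $\mu_D$, and let $\xi$ be the set of its edges with exactly one end in $\Lambda$. Let $S\subset\Lambda$ and $\widetilde S\subset D\setminus\Lambda$ be the sets of their ends. Since $\omega^\vp\le1$, each value of $\xi$ has probability
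\[
\P(\xi)\le Z^\vp(\Lambda\setminus S)\,Z^\vp\big(D\setminus(\Lambda\cup\widetilde S)\big)/Z^\vp(D).
\]
If $S'$ achieves the maximum $W$, Lemma~\ref{lem:gauge}(3) gives
\[
e^W Z^\vp\big(D\setminus(\Lambda\cup\widetilde S)\big)\le Z^\vp\big(D\setminus(S'\cup\widetilde S)\big)\le e^{C\ell\log\ell}Z^\vp(D).
\]
Thus $\P(\xi)e^W\le e^{C\ell\log\ell}Z^\vp(\Lambda\setminus S)$. We take logarithms and expectations. The entropy of $\xi$ is at most $C\ell$, so
\begin{equation}\label{eq:step2}
W\le\E\log Z^\vp(\Lambda\setminus S)+C\ell\log\ell .
\end{equation}

\emph{Step 3: upper bound.} Put $\beta=1+|\lambda|$ and write $Z^\lambda$ for partition functions with weights $\omega(e)e^{\lambda\cdot\vec e}$. We claim that, for every realisation of $S$,
\begin{equation}\label{eq:upper}
\log Z^\lambda(\Lambda\setminus S)\le\ell^2F(\lambda)+C\beta\ell\log\ell .
\end{equation}
Any two perfect matchings of $\Lambda\setminus S$ have a common extension to $D$, so the cycles in their union enclose even numbers of vertices of $G$. The signs of $K$ are therefore Kasteleyn signs for $\Lambda\setminus S$. On $\Lambda\setminus S$ the factors $\theta^x$ only multiply rows and columns by phases. Hence, for every $\theta$, we have $Z^\lambda(\Lambda\setminus S)=|\det X|$, where $X$ is obtained from $K^\lambda_\theta$ by a perturbation of rank at most $k$, which removes the edges leaving $\Lambda$, followed by the deletion of at most $k$ rows and $k$ columns. Here $k\le C\ell$.

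The singular values, in decreasing order, satisfy $\varsigma_{i+k}(X)\le\varsigma_i(K^\lambda_\theta)$, and all of them are at most $e^{C\beta}$. For $0<\eta\le1$ we deduce
\[
|\det X|\le e^{C\beta k}\eta^{-2k}\prod_i\big(\varsigma_i(K^\lambda_\theta)+\eta\big)\le e^{C\beta k}\eta^{-2k}\prod_\zeta\big(|\det\widehat K^\lambda(\theta\zeta)|+e^{C\beta}\eta\big).
\]
Take logarithms, average over $\theta$, and use $\log(1+t)\le t^\gamma/\gamma$ for $0<\gamma\le1$. This gives
\[
\log Z^\lambda(\Lambda\setminus S)\le\ell^2F(\lambda)+C\ell\big(\beta+\log\tfrac1\eta\big)+\frac{\ell^2e^{C\beta}\eta^\gamma}{\gamma}\int|\det\widehat K^\lambda(\theta)|^{-\gamma}d\theta .
\]
For Laurent polynomials $Q$ of bounded degree and a small fixed $\gamma$, the integral $\int_{\T^2}|Q|^{-\gamma}$ is at most $C\|Q\|^{-\gamma}$, where $\|Q\|$ is the largest modulus of a coefficient. (In one variable, factorise and use H\"older's inequality; then apply this to each variable in turn.) So the last integral is at most $e^{C\beta}$. Choosing $\eta=(e^{C'\beta}\ell)^{-1/\gamma}$ with $C'$ large proves \eqref{eq:upper}.

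The sum of $d\vp(e)-\lambda\cdot\vec e$ over a perfect matching of $\Lambda\setminus S$ does not depend on the matching. Evaluating it on $M$ and using \eqref{eq:upper}, we obtain
\begin{equation}\label{eq:step3}
\E\log Z^\vp(\Lambda\setminus S)\le\ell^2F(\lambda)+\sum p(e)\big(d\vp(e)-\lambda\cdot\vec e\,\big)+C(\beta\ell\log\ell+T).
\end{equation}
The lemma follows from \eqref{eq:step1}, \eqref{eq:step2}, \eqref{eq:step3} and \eqref{eq:sums}.
\end{proof}

Given a compact set $\cC\subset N^\circ$, choose $L$ such that $\cH(s)\subset B(0,L-1)$ for all $s\in\cC$. For $s,\lambda\in\R^2$ define
\[
\Gamma(s,\lambda)=\max\big\{F(\lambda)-F(\lambda')-(\lambda-\lambda')\cdot s^\perp\ :\ |\lambda'|\le L\text{ or }\lambda'=\lambda\big\}.
\]
This function is continuous and non-negative. For $s\in\cC$, it vanishes exactly when $\lambda\in\cH(s)$.

\begin{proposition}\label{prop:dual}
Under the assumptions of Lemma~\ref{lem:L1}, with $r_0$ large enough and $\ell=\lfloor\sqrt r\rfloor$,
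\[
\int_{B(x,r/4)}\Gamma(\nabla u_\ell,\nabla\vp_\ell)\le Cr^{3/2}\log r .
\]
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:box}, almost everywhere on $B(x,r/3)$,
\[
\Gamma(\nabla u_\ell,\nabla\vp_\ell)\le m_\ell-\nabla\vp_\ell\cdot\nabla^\perp u_\ell+C(1+|\nabla\vp_\ell|)\frac{\log\ell}\ell+C\frac T{\ell^2}.
\]
Integrate against a smooth cutoff $0\le\chi\le1$ that is supported in $B(x,r/3)$, equals $1$ on $B(x,r/4)$ and has $|\nabla\chi|\le C/r$. By Lemma~\ref{lem:L1}, $\int_{B(x,r/2)}|\nabla\vp|\le Cr^2$ and $\int\chi T\le C\ell r^2$. So the last two terms contribute at most $Cr^2\ell^{-1}\log\ell$. By \eqref{eq:parts} and the same identity for $u_\ell,\vp_\ell$,
\[
\int\chi\,\big(m_\ell-\nabla\vp_\ell\cdot\nabla^\perp u_\ell\big)=\int\nabla\vp\cdot\Big[(u_\ell\nabla^\perp\chi)_\ell-u\,(\nabla^\perp\chi)_\ell\Big].
\]
The bracket at $y$ is an average of $(u_\ell(y')-u(y))\nabla^\perp\chi(y')$ over $y'\in\Lambda_y$, so it is $O(\ell/r)$ by \eqref{eq:lip}. This term is therefore at most $C\ell r$.
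\end{proof}

\subsection{Application to the inverse Kasteleyn matrix}

The last ingredient is that flatness on one scale implies flatness on all smaller ones, down to a constant.

\begin{proposition}\label{prop:persist}
For all $s\in N^\circ$ and $\kappa>0$ there are $\ve,r_*>0$ such that, if $u$ is $\ve$-flat with slope $s$ on $B(x,R)$, then it is $\kappa$-flat with slope $s$ on $B(x,r)$ for all $r\in[r_*,R]$.
\end{proposition}

Its proof occupies Sections~\ref{sec:liquid} and~\ref{sec:gas}. We first use it to conclude.

\begin{proof}[Proof of Proposition~\ref{prop:tempered}]
Let $u_n$ and $\vp_n$ be the mean height and the gauge of $D_n$, normalised at a fixed point. For each fixed $x$, the function $u_n$ is $o(1)$-flat with slope $s$ on $B(x,r_n/2)$. By Proposition~\ref{prop:persist}, for every $\kappa>0$, every $x$ and every $r\ge r_*(\kappa)$, it is $\kappa$-flat with slope $s$ on $B(x,r)$ once $n$ is large.

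Apply Lemma~\ref{lem:L1} with $\cC=\{s\}$ on balls of a fixed large radius. We get $\limsup_n|d\vp_n(e)|\le C$, with the same $C$ for all edges. By Lemma~\ref{lem:gauge}(2), any subsequence has a further subsequence along which $u_n\to u$, $\vp_n\to\vp$ and $K_{D_n}^{-1}\to A$ pointwise. The function $u$ satisfies \eqref{eq:T1}, the function $\vp$ is Lipschitz, and $|A(b,w)|\le e^{\vp(b)-\vp(w)}$. The bound of Proposition~\ref{prop:dual} passes to the limit, for all centres and all large radii.

It remains to show that
\begin{equation}\label{eq:growth}
\vp(y)-\vp(x)\le\max_{\lambda\in\cH(s)}\lambda\cdot(y-x)+o(|y-x|)
\end{equation}
uniformly as $|y-x|\to\infty$. Take any sequence of pairs $(x,y)$ with $r=8|y-x|\to\infty$, and let $\ell=\lfloor\sqrt r\rfloor$. Along a subsequence, $r^{-1}(\vp(x+r\,\cdot)-\vp(x))$ converges uniformly on $B(0,1/4)$ to a Lipschitz function $\Phi$, and so does the same rescaling of $\vp_\ell$. By \eqref{eq:T1}, $\nabla u_\ell\to s$ uniformly. Since $\nabla\vp_\ell$ is bounded, Proposition~\ref{prop:dual} shows that the mean distance from $\nabla\vp_\ell$ to $\cH(s)$ on $B(x,r/4)$ tends to $0$. As $\cH(s)$ is closed and convex, the weak limit $\nabla\Phi$ lies in $\cH(s)$ almost everywhere. Hence $\Phi(y')-\Phi(0)\le\max_{\lambda\in\cH(s)}\lambda\cdot y'$ on $B(0,1/4)$. This proves \eqref{eq:growth}, and with it \eqref{eq:T2}.
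\end{proof}

\subsection{Persistence of flatness for liquid slopes}\label{sec:liquid}

Fix the centre $x$ and define
\[
E(r)=\min_{l\text{ affine}}\frac1r\Big(\frac1{\pi r^2}\int_{B(x,r)}|u-l|^2\Big)^{1/2}.
\]
Let $l_r$ be the optimal function and $s(r)$ its slope. If $u$ is $\ve$-flat with slope $s$ on $B(x,r)$, then $E(r)+|s(r)-s|\le C\ve$. Conversely, by \eqref{eq:lip},
\begin{equation}\label{eq:interp}
\sup_{B(x,r)}|u-l_r|\le C\big(E(r)^{1/2}+r^{-1}\big)r .
\end{equation}
Also, for $r'\in[\tau r,r]$,
\begin{equation}\label{eq:near}
E(r')+|s(r')-s(r)|\le C_\tau E(r).
\end{equation}

\begin{lemma}\label{lem:decay}
Let $\cC\subset N^\circ\setminus\cG$ be compact. There are $\tau,\ve_1\in(0,1/16)$ with the following property. If $D$ contains $B(x,r)$, $s(r)\in\cC$ and $\ve:=\max(E(r),r^{-1/8})\le\ve_1$, then $E(\tau r)\le\ve/2$.
\end{lemma}

\begin{proof}
We choose $\tau$ at the end, depending only on $\cC$. If no $\ve_1$ works, there is a sequence of counterexamples with $\ve\to0$, and hence $r\to\infty$. We omit the index of this sequence. By \eqref{eq:interp}, Lemma~\ref{lem:L1} and Proposition~\ref{prop:dual} apply.

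Let $\cH(s(r))=\{\lambda_*\}$, $H=D^2F(\lambda_*)$ and $\ell=\lfloor\sqrt r\rfloor$. On $B(0,1/4)$ define
\[
v(y)=r^{-1}(u_\ell-l_r)(x+ry),\qquad a=\nabla^\perp v,\qquad g(y)=\nabla\vp_\ell(x+ry)-\lambda_* ,
\]
and abbreviate $\Gamma=\Gamma(s(r)+\nabla v,\lambda_*+g)$. The field $g$ is a gradient. Since $|u_\ell-u|\le C\ell=o(\ve r)$, we have
\[
\|v\|_2\le C\ve,\quad\|v\|_\infty\le C\ve^{1/2},\quad\|a\|_\infty\le C,\quad\|g\|_1\le C,\quad\int\Gamma\le C\frac{\log r}{\sqrt r}=o(\ve^2).
\]

Put $\widetilde F(g)=F(\lambda_*+g)-F(\lambda_*)-g\cdot s(r)^\perp$ and $Q(g)=\min(|g|^2,|g|)$. By convexity and Theorem~\ref{thm:KOS}(2), $\widetilde F\ge cQ$, and $\widetilde F$ is smooth near $0$ with $\nabla \widetilde F(0)=0$. By definition,
\[
\Gamma\ge\widetilde F(g)-\widetilde F(g')-(g-g')\cdot a\qquad\text{for all }|g'|\le1 .
\]
Taking $g'$ to be a small fixed multiple of $a$ gives
\begin{equation}\label{eq:G1}
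c\big(|a|^2+Q(g)\big)\le\Gamma+g\cdot a .
\end{equation}
When $|g|$ is below a small constant, taking $g'-g$ to be a small fixed multiple of $a-\nabla\widetilde F(g)$ gives $\Gamma\ge c|a-\nabla\widetilde F(g)|^2$. Consequently
\begin{equation}\label{eq:G2}
|a-Hg|\le C\big(\Gamma^{1/2}+Q(g)\big).
\end{equation}
This also holds for larger $|g|$, because $a$ is bounded.

Let $0\le\chi\le1$ be a smooth cutoff supported in $B(0,1/4)$ and equal to $1$ on $B(0,1/8)$. As $g$ is a gradient,
\[
\int\chi^4g\cdot a=-\int v\,g\cdot\nabla^\perp(\chi^4)\le C\int\chi^3|v||g| .
\]
Let $\delta>0$. Where $|g|\le1$, the last integrand is at most $\delta\chi^4|g|^2+C_\delta v^2$. Where $|g|>1$, it is at most $\delta\chi^4|g|+C_\delta v^4|g|$. Both $\int v^2$ and $\int v^4|g|$ are $O(\ve^2)$. Taking $\delta$ small and integrating \eqref{eq:G1} against $\chi^4$, we obtain
\[
\int_{B(0,1/8)}|\nabla v|^2+Q(g)\le C\ve^2 .
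\]

Along a subsequence, $H$ converges to some $H_\infty$, and $v/\ve$ converges on $B(0,1/8)$ to some $V$, weakly in $H^1$ and strongly in $L^2$. By \eqref{eq:G2}, $(g-H^{-1}a)/\ve\to0$ in $L^1(B(0,1/8))$. Since $g$ is curl free,
\[
\nabla^\perp\cdot\big(H_\infty^{-1}\nabla^\perp V\big)=0 .
\]
This is an elliptic equation with constant coefficients. Its ellipticity and $\|V\|_2$ are controlled by $\cC$ alone. So $V$ is within $C\tau^2$ of an affine function on $B(0,\tau)$, and $\limsup E(\tau r)/\ve\le C\tau$ with $C$ depending only on $\cC$. This is a contradiction if $C\tau<1/2$.
\end{proof}

\begin{corollary}\label{cor:liquid}
Proposition~\ref{prop:persist} holds for $s\in N^\circ\setminus\cG$, with $\ve$ and $r_*$ uniform over compact subsets of $N^\circ\setminus\cG$.
\end{corollary}

\begin{proof}
Apply Lemma~\ref{lem:decay} with $\cC$ a compact neighbourhood of the given subset. Put $R_j=\tau^jR$ and $\delta_j=\max(E(R_j),R_j^{-1/8})$, for those $j$ with $R_j\ge r_*$. As long as the lemma applies, $\delta_{j+1}\le\delta_j/2+R_{j+1}^{-1/8}$. Summing, and using \eqref{eq:near},
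\[
\sum_{i\le j}\delta_i+|s(R_j)-s|\le C\big(\ve+r_*^{-1/8}\big).
\]
If $\ve$ is small and $r_*$ is large, this shows by induction that the lemma applies at every such $j$. We conclude by \eqref{eq:near} and \eqref{eq:interp}.
\end{proof}

\subsection{Persistence of flatness for the remaining slopes}\label{sec:gas}

At a gaseous slope we cannot linearise. However, such a slope is surrounded by liquid ones, and by Corollary~\ref{cor:liquid} the local slope stops drifting once it reaches them. A qualitative statement about minimisers is therefore enough. We prove it by the doubling of variables of Ishii and Lions \cite{IL}.

\begin{lemma}\label{lem:cont}
Let $\cC\subset N^\circ$ be compact and $\kappa>0$. For $\ve$ small enough, every minimiser $v$ with $\osc(v(y)-s\cdot y)\le\ve$ for some $s\in\cC$ is differentiable at $0$ and satisfies $|v(y)-v(0)-s\cdot y|\le\kappa|y|$ on the unit disc.
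\end{lemma}

\begin{proof}
By compactness it suffices to treat a single $s$, and to obtain the bound $2\kappa|y|$. We may assume that $\kappa$ is so small that the annulus $\{\kappa/4\le|q-s|\le2\kappa\}$ lies in $N^\circ\setminus\cG$. Constants may depend on $s$ and $\kappa$. Put $f(y)=v(y)-s\cdot y$.

Along a segment as in Theorem~\ref{thm:DS}, $f$ varies at rate at least $\operatorname{dist}(s,\partial N)$. So, for small $\ve$, the function $v$ is $C^1$ on $B(0,3/4)$. Near a point where $\nabla v\in N^\circ\setminus\cG$, it is then smooth by elliptic regularity and satisfies $\operatorname{tr}(D^2\sigma(\nabla v)D^2v)=0$.

Let $\varrho(t)=\kappa(t-t^2/4)$, and for $|x|,|y|\le1/2$ put
\[
\Psi(x,y)=f(x)-f(y)-\varrho(|x-y|)-4\ve(|x|^2+|y|^2).
\]
If $\Psi\le0$, setting one variable to $0$ gives the desired bound on $B(0,1/2)$. Outside this ball it follows from $\osc f\le\ve$.

Suppose instead that $\Psi$ has a positive maximum at $(x,y)$. Both points are interior, and $t=|x-y|>0$. Since $f$ is Lipschitz, $\ve(|x|^2+|y|^2)\le Ct$. With $n=(x-y)/t$,
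\[
\nabla f(x)=\varrho'(t)n+8\ve x,\qquad\nabla f(y)=\varrho'(t)n-8\ve y .
\]
So $\nabla v(x)$ and $\nabla v(y)$ lie in the annulus. The matrices $a_x=D^2\sigma(\nabla v(x))$ and $a_y=D^2\sigma(\nabla v(y))$ therefore satisfy $a_x,a_y\ge2cI$ and $|a_x-a_y|^2\le C\ve t$. The second order condition at the maximum reads
\[
D^2v(x)\xi\cdot\xi-D^2v(y)\eta\cdot\eta\le J(\xi-\eta)\cdot(\xi-\eta)+8\ve(|\xi|^2+|\eta|^2)
\]
for all $\xi,\eta\in\R^2$, where $J$ is the Hessian of $\varrho(|\cdot|)$ at $x-y$. We have $|J|\le C/t$ and $Jn\cdot n=-\kappa/2$.

Let $\alpha=(a_x-c\,n\otimes n)^{1/2}$ and $\beta=(a_y-c\,n\otimes n)^{1/2}$, so that $|\alpha-\beta|^2\le C\ve t$. Sum the inequality over the three pairs $(\xi,\eta)=(\alpha e_1,\beta e_1)$, $(\alpha e_2,\beta e_2)$ and $(\sqrt c\,n,-\sqrt c\,n)$, where $e_1,e_2$ is the standard basis. We get
\[
0=\operatorname{tr}\big(a_xD^2v(x)\big)-\operatorname{tr}\big(a_yD^2v(y)\big)\le C\ve-2c\kappa ,
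\]
which is impossible for small $\ve$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:persist}]
It suffices to obtain $5\kappa$-flatness for all small $\kappa$. We may thus assume that the closed disc of radius $2\kappa$ around $s$ lies in $N^\circ$, and that the annulus $\mathcal A=\{\kappa\le|q-s|\le2\kappa\}$ avoids $\cG$. Choose $\ve$ small enough for Corollary~\ref{cor:liquid} applied to $\mathcal A$ and $\kappa$, and for Lemma~\ref{lem:cont} applied to the disc and $\kappa/2$.

We claim that the following holds for all $r$ above some constant. If $u$ is $\ve$-flat on $B(x,r)$ with a slope $s'$ satisfying $|s'-s|\le\kappa$, then there are $r'\in(0,r/2]$ and $s''$ with $|s''-s'|\le\kappa$ such that
\begin{itemize}
\item $u$ is $\ve$-flat with slope $s''$ on $B(x,r')$;
\item $u$ is $3\kappa$-flat with slope $s'$ on $B(x,t)$ for all $t\in[r',r]$.
\end{itemize}
Otherwise, take counterexamples with $r\to\infty$. Along a subsequence the slopes $s'$ converge and, by \eqref{eq:lip} and Theorem~\ref{thm:VP}, the rescaled mean heights converge uniformly to a minimiser $v$. Lemma~\ref{lem:cont} applies to $v$. Let $s''=\nabla v(0)$, and choose $\tau\le1/2$ such that $v(y)-s''\cdot y$ has oscillation at most $\ve\tau/2$ on $B(0,\tau)$. Far enough along the subsequence, $s''$ and $r'=\tau r$ have the required properties. This contradiction proves the claim.

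Let $r_*$ exceed the constant of the claim and that of Corollary~\ref{cor:liquid}. Starting from the radius $R$ and the slope $s$, apply the claim repeatedly, until the radius falls below $r_*$ or the slope is at distance more than $\kappa$ from $s$. On all the scales covered so far, $u$ is $5\kappa$-flat with slope $s$. In the first case we are done. In the second case the last slope lies in $\mathcal A$, because each step moves the slope by at most $\kappa$. By Corollary~\ref{cor:liquid}, $u$ is then $\kappa$-flat with that slope, and hence $5\kappa$-flat with slope $s$, on all the remaining scales down to $r_*$.
\end{proof}

\begin{thebibliography}{ADPZ}

\bibitem[Agg]{Agg} A.~Aggarwal, \emph{Universality for lozenge tiling local statistics}, Ann. of Math. 198 (2023).

\bibitem[AKM]{AKM} S.~Armstrong, T.~Kuusi and J.-C.~Mourrat, \emph{Quantitative stochastic homogenization and large-scale regularity}, Springer, 2019.

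\bibitem[ADPZ]{ADPZ} K.~Astala, E.~Duse, I.~Prause and X.~Zhong, \emph{Dimer models and conformal structures}, arXiv preprint, 2020.

\bibitem[AL]{AL} M.~Avellaneda and F.-H.~Lin, \emph{Compactness methods in the theory of homogenization}, Comm. Pure Appl. Math. 40 (1987).

\bibitem[BB]{BB} T.~Berggren and A.~Borodin, \emph{Geometry of the doubly periodic Aztec dimer model}, arXiv:2306.07482.

\bibitem[BBG]{BBG} T.~Berggren, A.~Borodin and T.~George, \emph{Dimer models on astroidal zig-zag graphs}, arXiv:2605.03896.

\bibitem[CLR]{CLR} D.~Chelkak, B.~Laslier and M.~Russkikh, \emph{Dimer model and holomorphic functions on t-embeddings of planar graphs}, Proc. London Math. Soc. 126 (2023).

\bibitem[CJY]{CJY} S.~Chhita, K.~Johansson and B.~Young, \emph{Asymptotic domino statistics in the Aztec diamond}, Ann. Appl. Probab. 25 (2015).

\bibitem[CKP]{CKP} H.~Cohn, R.~Kenyon and J.~Propp, \emph{A variational principle for domino tilings}, J. Amer. Math. Soc. 14 (2001).

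\bibitem[DS]{DS} D.~De Silva and O.~Savin, \emph{Minimizers of convex functionals arising in random surfaces}, Duke Math. J. 151 (2010); arXiv:0809.3816.

\bibitem[IL]{IL} H.~Ishii and P.-L.~Lions, \emph{Viscosity solutions of fully nonlinear second-order elliptic partial differential equations}, J. Differential Equations 83 (1990).

\bibitem[Ken97]{Ken97} R.~Kenyon, \emph{Local statistics of lattice dimers}, Ann. Inst. H. Poincar\'e Probab. Statist. 33 (1997).

\bibitem[Ken00]{Ken00} R.~Kenyon, \emph{Conformal invariance of domino tiling}, Ann. Probab. 28 (2000).

\bibitem[KO]{KO} R.~Kenyon and A.~Okounkov, \emph{Limit shapes and the complex Burgers equation}, Acta Math. 199 (2007).

\bibitem[KOS]{KOS} R.~Kenyon, A.~Okounkov and S.~Sheffield, \emph{Dimers and amoebae}, Ann. of Math. 163 (2006).

\bibitem[Kuc]{Kuc} N.~Kuchumov, \emph{Limit shapes for the dimer model}, arXiv:1712.08396.

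\bibitem[Kuo]{Kuo} E.~Kuo, \emph{Applications of graphical condensation for enumerating matchings and tilings}, Theoret. Comput. Sci. 319 (2004).

\bibitem[Las]{Las} B.~Laslier, \emph{Local limits of lozenge tilings are stable under bounded boundary height perturbations}, arXiv:1709.01370.

\bibitem[She]{She} S.~Sheffield, \emph{Random surfaces}, Ast\'erisque 304 (2005).

\end{thebibliography}

\end{document}
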